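\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{slogan}[lemma]{Slogan}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\End}{\operatorname{End}}
\newcommand{\euc}{|{\cdot}|}

\begin{document}

\title{The triviality of gapped injective PEPS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a two-dimensional injective projected entangled pair state lies in the trivial phase whenever its parent Hamiltonian has a spectral gap uniformly over all regions. It is joined to a product state by a uniformly gapped path of frustration-free nearest-neighbor Hamiltonians. No symmetry, ancillas, or smallness assumptions are needed. In particular, no chiral phase of bosons or fermions contains such a state. The path comes from a stability theorem: modifications of the bonds along well-separated lines cannot close the gap, however strong they are.
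\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\subsection{Overview}

An injective matrix product state can be deformed to a product state without closing the gap of its parent Hamiltonian \cite{CGW,SPC}. This is because in one dimension injectivity guarantees a gap \cite{FNW}, so that any path of injective tensors will do.

For projected entangled pair states (PEPS) in two dimensions this reasoning fails, since a path of injective tensors can pass through a critical point \cite{VWPC}. The classification of Schuch--P\'erez-Garc\'ia--Cirac \cite{SPC} therefore requires the gap to survive the deformation of the tensors to isometries. This leaves a basic question: \emph{if an injective PEPS is gapped, must it lie in the trivial phase?} The question includes that of whether such a state can be chiral. To our knowledge, a positive answer was known only for Gaussian fermionic PEPS \cite{WTSC}, and in regimes where a gap criterion can be checked along an entire path, such as for tensors close to isometries \cite{SPC,BSCT}.

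We answer the question affirmatively for arbitrary injective tensors, with ``gapped'' understood to mean gapped uniformly over all regions. The method may be summarized as follows.

\begin{slogan}\label{slogan}
A gapped injective PEPS can be cut along a line without closing its gap. Cutting along sparse parallel lines leaves a collection of strips, which are one-dimensional and hence trivial.
\end{slogan}

\noindent The remainder of this introduction makes these assertions precise.

\subsection{Injective PEPS and their parent Hamiltonians}

Let $\TT=(\ZZ/n)^2$ be the discrete torus, where $n\geq3$, and let $E$ be its set of bonds. To each bond $e$ we attach the space $V_e=\CC^D\otimes\CC^D$, with one factor at each endpoint. For $F\subset E$ we put $V_F=\bigotimes_{e\in F}V_e$. Regrouping factors gives $V_E=\bigotimes_{v\in\TT}(\CC^D)^{\otimes4}$. At each site we are given an injective map
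\[
T_v:(\CC^D)^{\otimes4}\longrightarrow\CC^d ,
\]
scaled so that its singular values lie in $[1,\kappa]$. We put $T=\bigotimes_vT_v$.

A \emph{bond configuration} is a family $\omega=(\omega_e)$ of unit vectors $\omega_e\in V_e$; we write $\omega_F=\bigotimes_{e\in F}\omega_e$. For a bond $e=uv$, let $h_e(\omega)$ be the orthogonal projection on $\CC^d\otimes\CC^d$ with kernel $(T_u\otimes T_v)(\omega_e\otimes(\CC^D)^{\otimes6})$. For $\Lambda\subset\TT$ we put
\[
H_\Lambda(\omega)=\sum_{e\subset\Lambda}h_e(\omega).
\]
The kernel of $H_\TT(\omega)$ is spanned by $T\omega_E$.

Let $\Omega$ be the configuration in which every bond is maximally entangled. Then $T\Omega_E$ is the \emph{injective PEPS} defined by the $T_v$, and $H_\Lambda:=H_\Lambda(\Omega)$ is its \emph{parent Hamiltonian}. If instead $\omega_e=|00\rangle$ for all $e$, then $T\omega_E=\bigotimes_vT_v|0000\rangle$ is a product state.

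We say that an operator $H\geq0$ \emph{has gap $\gamma$} if its spectrum avoids $(0,\gamma)$. Its kernel may have any dimension.

\begin{definition}\label{def.gap}
The PEPS is \emph{uniformly gapped}, with gap $\gamma\in(0,1]$, if $H_\Lambda$ has gap $\gamma$ for every $\Lambda\subset\TT$.
\end{definition}

By a \emph{constant} we mean a positive number depending only on $D$, $\kappa$ and $\gamma$. In particular, constants do not depend on $n$.

\subsection{The cost of opening a line}\label{sub.cost}

To \emph{open} a set $F$ of bonds is to allow an arbitrary vector $\xi\in V_F$ in place of $\Omega_F$. The resulting states determine a Hilbert norm
\[
\nu_F(\xi)=\frac{|T(\xi\otimes\Omega_{E\setminus F})|}{|T\Omega_E|}
\]
on $V_F$. Here and below, $\euc$ denotes a Euclidean norm. We compare Hilbert norms on a common space by the metric
\[
\delta(\nu,\nu')=\sup_{\xi\neq0}\big|\log\nu(\xi)-\log\nu'(\xi)\big|,
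\]
and we measure the interaction between disjoint sets of bonds by
\[
\Delta(F,F')=\delta(\nu_{F\cup F'},\,\nu_F\otimes\nu_{F'}).
\]

A gap controls the correlations of bounded operators, with an error $e^{-\mu r}$ at distance $r$. But an operator that changes $r$ bonds may have norm $e^{Cr}$, and nothing forces $C<\mu$. This is the obstacle to Slogan \ref{slogan}.

We avoid it by opening a line in $N$ rounds, each of which treats every $N$th site. On a segment of length $r$, a single round costs only $e^{Cr/N}$. Since $\mu$ is the same in every round, we can choose $N$ in advance so that the decay wins. We then show that this small exponential cost improves itself to a bounded one, which allows the next round to begin.

\subsection{Main theorems}

Theorems \ref{thm.A}, \ref{thm.B} and \ref{thm.C} concern a uniformly gapped injective PEPS. The first uses the following notation.
\begin{itemize}
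\item For a set $S$ of sites, $F(S)$ is the set of bonds meeting $S$. We abbreviate $V_S=V_{F(S)}$ and $\nu_S=\nu_{F(S)}$.
\item A set of sites is \emph{thin} if it lies in a union of three columns.
\item An \emph{arc} is a set of cyclically consecutive rows, or of cyclically consecutive columns.
\item A bond has \emph{height} $y$ if it lies in row $y$ or joins row $y$ to row $y+1$. For a set $J$ of rows, $F[J]$ is the set of bonds of $F$ with height in $J$.
\item Given a site $v$, we write $S_r$ for the set of sites of $S$ lying at most $r$ rows away from $v$.
\end{itemize}

\begin{maintheorem}[Factorization along lines (proved in Part \ref{part.norms})]\label{thm.A}
There is a constant $K$ such that the following hold for every thin set $S$, every arc $J$ of rows, and every integer $r\geq K$.
\begin{enumerate}
\item We have $\Delta\big(F(S)[J],F(S)[J^c]\big)\leq K$.
\item If $S=S'\sqcup S''$, where $S''$ lies in the rows of $J$ and $S'$ lies more than $r$ rows away from $J$, then $\Delta(F(S'),F(S''))\leq Ke^{-r/K}$.
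\item For each site $v\notin S$ there is an invertible $g\in\End(V_{S_r\cup\{v\}})$, depending only on $v$ and $S_r$, such that
\[
\delta\big(\nu_{S\cup\{v\}},\,(\nu_S\otimes\euc)\circ g\big)\leq Ke^{-r/K}.
\]
\end{enumerate}
\end{maintheorem}

These estimates are multiplicative, so they hold no matter which vectors we place on the open bonds. This gives the first half of Slogan \ref{slogan}.

\begin{maintheorem}[Line defects preserve the gap (proved in Part \ref{part.path})]\label{thm.B}
There are constants $L\in\mathbb N$ and $\gamma'$ with the following property. Suppose that $n\geq2L$, and choose any set of columns at pairwise distance at least $L$. Let $\omega$ be any bond configuration that agrees with $\Omega$ on the bonds not meeting these columns. Then $H_\TT(\omega)$ has gap $\gamma'$.
\end{maintheorem}

The second half is our main result.

\begin{maintheorem}[Triviality of the phase (proved in Part \ref{part.path})]\label{thm.C}
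There are constants $L\in\mathbb N$, $\gamma''$ and $C$ such that for $n\geq2L$ there is a smooth path $(\omega(s))_{s\in[0,1]}$ of bond configurations with the following properties.
\begin{enumerate}
\item The state $T\omega(0)_E$ is the given PEPS, and $T\omega(1)_E$ is a product state.
\item For every $s$, the Hamiltonian $H_\TT(\omega(s))$ has a unique ground state and has gap $\gamma''$.
\item We have $\|\partial_sh_e(\omega(s))\|\leq C$ for all $e$ and $s$.
\end{enumerate}
If $L$ divides $n$, the path can be taken $L$-periodic and independent of $n$.
\end{maintheorem}

For translation-invariant states, the hypothesis can be stated in the plane.

\begin{maincorollary}\label{cor.D}
Suppose that the parent Hamiltonian of an injective tensor has gap $\gamma$ on every finite subset of $\ZZ^2$. Then the conclusion of Theorem \ref{thm.C} holds on all sufficiently large tori.
\end{maincorollary}

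All of these results hold for fermionic PEPS as well; see \S\ref{sub.fermions}.

\subsection{Miscellaneous remarks}

\begin{remark}
Theorem \ref{thm.C} gives triviality in the sense of gapped paths, as in \cite{SPC}. By quasi-adiabatic continuation \cite{HW,BMNS}, the PEPS is therefore obtained from a product state by a quasi-local Hamiltonian evolution of bounded duration. A normal PEPS becomes injective after blocking sites, and our results apply to the blocked PEPS. In that case the hypothesis concerns only unions of blocks.
\end{remark}

\begin{remark}
Every invariant of gapped phases takes its trivial value on these states. This applies for instance to the index of Sopenko \cite{Sop}, which shows that free-fermion phases with Chern number not divisible by $48$ remain nontrivial under interactions. Earlier obstructions to chirality include the free-fermion theorems of Dubail--Read \cite{DR} and Bachmann--Du--Fraas \cite{BDF}, and the theorem of Lemm--Mozgunov \cite{LM} excluding linearly dispersing edge modes in frustration-free systems. See \cite{CPSV} for a survey.
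\end{remark}

\begin{remark}
Definition \ref{def.gap} asks for more than a gap of $H_\TT$, and we do use it on regions that are not rectangles. We do not know whether a gap on tori alone, or on rectangles alone, suffices for Theorem \ref{thm.C}. For a translation-invariant tensor the condition can be certified on the subsets of a single finite box, as the proof of Corollary \ref{cor.D} shows. Our constants are effective but very poor.
\end{remark}

\begin{remark}
The norms $\nu_F$ are a form of the boundary states of a PEPS. Kastoryano--Lucia--P\'erez-Garc\'ia \cite{KLP} deduce a gap from an approximate factorization of boundary states, whereas we need an implication in the opposite direction. The principle behind Theorem \ref{thm.B}, that a line in a two-dimensional system supports no phase transition of its own, goes back for classical spins to Martinelli--Olivieri--Schonmann \cite{MOS}.
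\end{remark}

\subsection{Outline}

Apart from linear algebra, the only outside result used in the proofs is the detectability lemma, which we state in \S\ref{sub.cones}.
\begin{itemize}
\item Part \ref{part.norms} proves Theorem \ref{thm.A}. We collect consequences of a gap in \S\ref{sec.gap}, open a bounded number of bonds in \S\ref{sec.bonds}, and open entire lines in \S\ref{sec.lines}.
\item Part \ref{part.path} proves the remaining results. We give a one-dimensional gap criterion in \S\ref{sec.oned}, apply it to line defects in \S\ref{sec.defects}, and construct the path in \S\ref{sec.path}.
\end{itemize}

\subsection{Notation and conventions}\label{sub.notation}

\begin{enumerate}
\item Each $h_e(\omega)$ commutes with the projections onto the ranges of the $T_v$. On every joint eigenspace of these projections other than the range of $T$, we have $H_\TT(\omega)\geq1$. So we may and will work on the range of $T$. We identify it with the space $\cH=V_E$, equipped with the norm $\|\xi\|=|T\xi|$.

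\item The Hilbert space $\cH$ is a tensor product over sites, and supports of operators refer to this factorization. Adjoints and unadorned operator norms are taken in $\cH$. Distances are graph distances.

\item An endomorphism of $V_F$ acts on $V_{F'}$ for every $F'\supset F$ by tensoring with the identity, and we do not change its name. On $\cH$ it is supported on the endpoints of $F$, and its norm is at most $\kappa^{2|F|}$ times its Euclidean operator norm. We write $\|x\|_{F'}$ for the operator norm with respect to $\nu_{F'}$, and $\|x\|_S=\|x\|_{F(S)}$. Thus $\|x\|_E=\|x\|$.

\item Given $\omega$, we put $r_e=1-|\omega_e\rangle\langle\omega_e|\in\End(V_e)$. This has the same kernel as $h_e(\omega)$, so
\begin{equation}\label{eq.re}
\|r_e\xi\|\leq\kappa^2\|h_e(\omega)\xi\| .
\end{equation}

\item The letter $C$ denotes a constant that may change from line to line. We put $c=2\log\kappa$.
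\end{enumerate}

\part{The norms on open bonds}\label{part.norms}

In this part we prove Theorem \ref{thm.A}. Only the original configuration $\Omega$ appears in the argument. The lemmas of \S\ref{sec.gap} are stated for general Hamiltonians, since we will use them again in Part \ref{part.path}.

\section{Consequences of a gap}\label{sec.gap}

The techniques of this section are known; compare \cite{GH} for Lemma \ref{lem.cluster} and \cite{FNW,KL} for Lemma \ref{lem.glue}. We prove the versions that we need.

\subsection{Pairs of projections}

Let $Q,Q'$ be orthogonal projections, and let $Q''$ project onto the intersection of their ranges. For $\alpha\geq0$ we have
\begin{equation}\label{eq.jordan}
\|QQ'-Q''\|\leq\alpha
\quad\Longleftrightarrow\quad
(1-Q)+(1-Q')\geq(1-\alpha)(1-Q'').
\end{equation}
Indeed, by Jordan's lemma the space splits into orthogonal invariant blocks of dimension at most two. The claim is clear on one-dimensional blocks. On a block where the two ranges are distinct lines at angle $\varphi$, the norm on the left is $\cos\varphi$, and the sum on the right has eigenvalues $1\pm\cos\varphi$.

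\subsection{Light cones}\label{sub.cones}

Let $H=\sum_{e\in X}h_e$ be any sum of orthogonal projections, with $h_e$ supported on the endpoints of $e$. Suppose that $H$ has gap $\gamma$, and let $P$ project onto its kernel. Each bond meets six others, so $X$ splits into seven families of pairwise disjoint bonds. Let $\Pi_i$ be the product of the $1-h_e$ over the $i$th family, and put $\Pi=\Pi_1\cdots\Pi_7$.

The \emph{detectability lemma} \cite{AALV}, in the form given in \cite{AAV}, says the following. If each $h_e$ commutes with all but at most $g$ of the others, then the product of the $1-h_e$, in any order, has norm at most $(1+\gamma/g^2)^{-1/2}$ on $(\ker H)^\perp$. Hence
\begin{equation}\label{eq.DL}
\|\Pi^m-P\|\leq\theta^m,\qquad\text{where }\theta=(1+\gamma/36)^{-1/2}.
\end{equation}
We put $\mu=-\frac17\log\theta$. For a set $U$ of sites, we write $U^{+j}$ for the set of sites within distance $j$ of $U$.

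\begin{lemma}\label{lem.cone}
There is a product $W_m$ of projections $1-h_e$ with $e\subset U^{+7m}$ such that $\Pi^m\xi=W_m\xi$ whenever $\xi$ is annihilated by all $h_e$ with $e\cap U=\varnothing$. The same holds for $\Pi^*$.
\end{lemma}

\begin{proof}
In $\Pi_i\xi$ we may omit the factors whose bonds miss $U$. The resulting vector is annihilated by all $h_e$ with $e\cap U^{+1}=\varnothing$, since these commute with the remaining factors. Now repeat.
\end{proof}

\begin{lemma}\label{lem.cluster}
Let $A$ be supported on $U$.
\begin{enumerate}
\item We can write $PA(1-P)=\sum_{m\geq0}Z_m$, where $\|Z_m\|\leq2\theta^m\|A\|$ and $Z_m$ vanishes on the common kernel of the $h_e$ with $e\subset U^{+7(m+1)}$.
\item If $B$ is supported at distance at least $\rho$ from $U$, then
\[
\|PA(1-P)BP\|\leq Ce^{-\mu\rho}\|A\|\,\|B\| .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $Z_m=PA(\Pi^m-\Pi^{m+1})$. The sum and the norm bound follow from \eqref{eq.DL}. Applying Lemma \ref{lem.cone} to $\Pi^*$ and the range of $A^*P$ gives $Z_m=PA(W_m^*-W_{m+1}^*)$. Both $W_m^*$ and $W_{m+1}^*$ fix the common kernel in question, which proves (1). For (2), note that $Z_mBP=0$ whenever $7(m+1)<\rho$.
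\end{proof}

\subsection{Gluing strips}

Let $H$ again be a sum of nearest-neighbor projections, now not assumed to be gapped. For an arc $B$ of columns, write $H_B$ for the sum of the terms whose bonds lie in $B$.

\begin{lemma}\label{lem.glue}
For every $\gamma>0$ there is an integer $w=w(\gamma)$ with the following property. If $n\geq8w$ and $H_B$ has gap $\gamma$ for every arc $B$ of at most $4w$ columns, then $H$ has gap $\gamma/4$. The same holds for rows.
\end{lemma}

\begin{proof}
Choose $m$ with $\theta^m\leq1/4$, and put $w=7m$. Partition the columns cyclically into arcs $A_i$, all of length $w$ except for one whose length lies in $[w,2w)$. Put $B_i=A_i\cup A_{i+1}$, and let $P_i$ project onto $\ker H_{B_i}$.

Form $\Pi$ and $P$ for the Hamiltonian $H_{B_i\cup B_{i+1}}$, and apply Lemma \ref{lem.cone} with $U=A_i$. The factors of $W_m$ lie in $B_i$, so
\[
P_i\Pi^mP_{i+1}=P_iW_mP_{i+1}=P_iP_{i+1}.
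\]
Thus $\|P_iP_{i+1}-P\|\leq1/4$ by \eqref{eq.DL}.

Put $k_i=1-P_i$. By \eqref{eq.jordan}, $k_i+k_{i+1}$ has gap $3/4$, so that $k_ik_{i+1}+k_{i+1}k_i\geq-\frac14(k_i+k_{i+1})$. Nonconsecutive $k_i$ have disjoint supports, so their products are positive. It follows that $(\sum k_i)^2\geq\frac12\sum k_i$. Finally, each bond lies in one or two of the $B_i$. Hence $H$ has the same kernel as $\sum k_i$, and $H\geq\frac12\sum H_{B_i}\geq\frac\gamma2\sum k_i$.
\end{proof}

\section{Opening bonds}\label{sec.bonds}

We now fix a uniformly gapped injective PEPS. In \S\ref{sub.compare} we record what follows from injectivity alone, and in \S\ref{sub.compress} we bring in the gap.

\subsection{Comparison of norms}\label{sub.compare}

The metric $\delta$ is unchanged if both norms are tensored with the same Hilbert norm, or precomposed with the same invertible operator. We use this without comment.

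\begin{lemma}\label{lem.open}
Let $F$ and $G$ be disjoint sets of bonds.
\begin{enumerate}
\item We have $\delta(\nu_{F\cup G},\nu_F\otimes\euc)\leq c|G|$.
\item Adding one bond to $F$ or to $G$, or removing one, changes $\Delta(F,G)$ by at most $2c$.
\item For $x\in\End(V_F)$ we have $\|x\|_{F\cup G}\leq e^{2\Delta(F,G)}\|x\|_F$. In particular, $\|x\|\leq e^{4c|F|}\|x\|_F$.
\end{enumerate}
\end{lemma}

\begin{proof}
Replace $T_v$ by the identity at each endpoint of $G$. This gives a norm $\|{\cdot}\|'$ on $V_E$ with $\|{\cdot}\|'\leq\|{\cdot}\|\leq\kappa^{2|G|}\|{\cdot}\|'$, which is the tensor product of a Hilbert norm on $V_{E\setminus G}$ and the Euclidean norm on $V_G$. Put $\nu(\xi)=\|\xi\otimes\Omega_{E\setminus F}\|'/\|\Omega_E\|$. Both norms in (1) lie between $\nu\otimes\euc$ and $\kappa^{2|G|}\nu\otimes\euc$, which proves (1).

Part (2) follows by applying (1) to each of the two norms in the definition of $\Delta$. The first claim of (3) holds because $x$ has norm $\|x\|_F$ with respect to $\nu_F\otimes\nu_G$. The second follows from (2), since $\Delta(\varnothing,G)=0$.
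\end{proof}

\subsection{Compressions}\label{sub.compress}

For a set $S$ of sites, put
\[
\cK_S=\ker H_{\TT\setminus S}=V_S\otimes\Omega_{E\setminus F(S)}\subset\cH,
\]
and let $P_S$ be the orthogonal projection onto this subspace. Up to an overall scalar, $\cK_S$ is the Hilbert space $(V_S,\nu_S)$. So for an operator $A$ on $\cH$, we may regard the compression $P_SAP_S$ as an element
\[
A_S\in\End(V_S).
\]
The next lemma says that a compression barely notices distant sites. The coefficient of $\|A_{S'}\|_{S'}$ in its second part is exactly $1$, which is what will allow us to apply it repeatedly.

\begin{lemma}\label{lem.step}
Let $S'\subset S$ with $|S\setminus S'|\leq6$, and let $A$ be supported at distance at least $\rho$ from $S\setminus S'$.
\begin{enumerate}
\item We have $\|A_S-A_{S'}\|_S\leq Ce^{-\mu\rho}\|A\|$.
\item If $A$ is self-adjoint, then $\|A_S\|_S\leq\|A_{S'}\|_{S'}+Ce^{-\mu\rho}\|A\|$.
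\end{enumerate}
\end{lemma}

\begin{proof}
Put $G=F(S)\setminus F(S')$, so that $|G|\leq24$. By Lemma \ref{lem.open}(1), both claims are trivial for $\rho<2$, so assume that $\rho\geq2$. Choose a Euclidean orthonormal basis $|i\rangle$ of $V_G$, and define elements of $\End(V_G)$ by
\[
a_i=|i\rangle\langle\Omega_G|,\qquad b_i=|\Omega_G\rangle\langle i|,\qquad q=|\Omega_G\rangle\langle\Omega_G| .
\]
Their number and their norms are bounded by constants. They are supported at distance at least $\rho-1$ from the support of $A$, and so they commute with $A$.

A vector $\xi\in\cK_S$ can be written as $\sum_ia_i\xi_i$ with $\xi_i=b_i\xi\in\cK_{S'}$. We have
\[
A_S\xi=\sum_iP_Sa_iA\xi_i
\qquad\text{and}\qquad
A_{S'}\xi=\sum_ia_iP_{S'}A\xi_i=\sum_iP_Sa_iP_{S'}A\xi_i .
\]
Therefore
\[
(A_S-A_{S'})\xi=\sum_iP_Sa_i(1-P_S)A\xi_i+\sum_iP_Sa_i(P_S-P_{S'})A\xi_i .
\]
Lemma \ref{lem.cluster}(2), applied to $H_{\TT\setminus S}$, bounds the first sum. For the second, note that $A\xi_i=qA\xi_i$, and that $(P_S-P_{S'})qP_S=0$ because $q\cK_S=\cK_{S'}$. Hence
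\[
(P_S-P_{S'})A\xi_i=(P_S-P_{S'})\,P_Sq(1-P_S)A\xi_i ,
\]
and the same lemma applies. This proves (1).

If $A$ is self-adjoint, then $\|A_S\|_S$ is the spectral radius of $A_S$. It is therefore at most the operator norm of $A_S$ with respect to $\nu_{S'}\otimes\euc$. With respect to that norm, $A_{S'}$ has operator norm exactly $\|A_{S'}\|_{S'}$, while $A_S-A_{S'}$ has operator norm at most $e^{48c}\|A_S-A_{S'}\|_S$ by Lemma \ref{lem.open}(1). So (2) follows from (1).
\end{proof}

\section{Opening lines}\label{sec.lines}

In this section we carry out the induction described in \S\ref{sub.cost}. We set it up in \S\ref{sub.setup}. The inductive step passes from operator norms (\S\ref{sub.opnorms}) to compressions (\S\ref{sub.locality}), then to the opening of a single site (\S\ref{sub.site}), and finally back to factorization (\S\ref{sub.close}).

\subsection{The induction on density}\label{sub.setup}

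Fix integers $k\geq2$ and $N\geq1$ with
\begin{equation}\label{eq.kN}
\mu(k-1)\geq288c\qquad\text{and}\qquad\mu N\geq288ck .
\end{equation}
Label the rows $0,\dots,n-1$. For $0\leq m\leq N$, let $\cS_m$ be the collection of thin sets that only meet rows whose labels are congruent modulo $N$ to one of $0,\dots,m-1$. Each $\cS_m$ is closed under passing to subsets, $\cS_0$ contains only the empty set, and $\cS_N$ contains all thin sets. Put
\[
\lambda_m=\max_{S\in\cS_m}\ \max_{J}\ \Delta\big(F(S)[J],F(S)[J^c]\big),
\]
where $J$ ranges over arcs of rows. Then $\lambda_0=0$.

Suppose that $m<N$ and that $\lambda_m$ is bounded by a constant. We will prove the three assertions of Theorem \ref{thm.A} for all $S\in\cS_{m+1}$. The first of them bounds $\lambda_{m+1}$ by a constant. Since $N$ is itself a constant, this will prove the theorem.

We write $C_m$ for constants that may depend on the bound for $\lambda_m$. Note that $\mu$, $k$ and $N$ do not depend on it.

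\subsection{Norms of operators}\label{sub.opnorms}

Fix $S\in\cS_{m+1}$ and a site $v$. The sets $S_j$ increase with $j$ and eventually equal $S$. They satisfy $|S_{j+1}\setminus S_j|\leq6$, and $|F(S_j)|\leq36j$ for $j\geq1$.

\begin{lemma}\label{lem.opnorm}
For $r\geq1$ and $x\in\End(V_{S_r})$, we have $\|x\|_S\leq C_me^{\mu r/2}\|x\|_{S_r}$.
\end{lemma}

\begin{proof}
We first pass from $S_r$ to $S_{kr}$, using the inductive hypothesis. The set $S_{kr}$ lies in an arc of at most $3kr$ rows, of which at most $3kr/N+2$ have label congruent to $m$. Deleting the sites in those rows leaves a member of $\cS_m$, and removes at most $12$ bonds per row. Let $J$ be the arc of rows at most $r$ rows away from $v$. By Lemma \ref{lem.open}(2),
\[
\Delta\big(F(S_{kr})[J],F(S_{kr})[J^c]\big)\leq\lambda_m+24c\,(3kr/N+2).
\]
The subsets $F(S_{kr})[J]$ and $F(S_r)$ of $F(S_{kr})$ differ only in vertical bonds at the two ends of $J$, of which there are at most six. Hence
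\[
\Delta\big(F(S_r),F(S_{kr})\setminus F(S_r)\big)\leq\lambda_m+72c+72ckr/N .
\]
By Lemma \ref{lem.open}(3) and \eqref{eq.kN}, we obtain
\begin{equation}\label{eq.window}
\|x\|_{S_{kr}}\leq C_me^{\mu r/2}\|x\|_{S_r}.
\end{equation}

We now pass from $S_{kr}$ to $S$, using the gap. Put $A=x^*x$. For $j\geq r$, the operator $x$ preserves $\cK_{S_j}$, and so $\|A_{S_j}\|_{S_j}=\|x\|_{S_j}^2$. The support of $A$ lies within $r+1$ rows of $v$, and hence at distance at least $j-r$ from $S_{j+1}\setminus S_j$. Moreover, $\|A\|\leq e^{288cr}\|x\|_{S_r}^2$ by Lemma \ref{lem.open}(3). Summing Lemma \ref{lem.step}(2) over $j\geq kr$ and using \eqref{eq.kN} gives
\[
\|x\|_S^2\leq\|x\|_{S_{kr}}^2+Ce^{-\mu(k-1)r}e^{288cr}\|x\|_{S_r}^2\leq\|x\|_{S_{kr}}^2+C\|x\|_{S_r}^2 .
\]
Together with \eqref{eq.window}, this proves the lemma.
\end{proof}

\subsection{Locality of compressions}\label{sub.locality}

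Let $A$ be supported within distance $1$ of $v$. By Lemma \ref{lem.step}(1), the operator $A_{S_{j+1}}-A_{S_j}\in\End(V_{S_{j+1}})$ has norm at most $Ce^{-\mu j}\|A\|$ with respect to $\nu_{S_{j+1}}$. By Lemma \ref{lem.opnorm}, it has norm at most $C_me^{-\mu j/2}\|A\|$ with respect to $\nu_S$. Summing over $j\geq r$, we find that
\begin{equation}\label{eq.local}
\|A_S-A_{S_r}\|_S\leq C_me^{-\mu r/2}\|A\| .
\end{equation}

\subsection{Opening a site}\label{sub.site}

Suppose now that $v\notin S$ and $r\geq1$. Put $G=F(S\cup\{v\})\setminus F(S)$. This set has at most four elements, and it does not change if we replace $S$ by $S_r$. As before, let $a_i=|i\rangle\langle\Omega_G|$, and put
\[
M_S=\sum_{i,j}|i\rangle\langle j|\otimes(a_i^*a_j)_S\in\End(V_G\otimes V_S).
\]
The vector $\zeta=\sum_i|i\rangle\otimes\xi_i$ corresponds to $\sum_ia_i(\xi_i\otimes\Omega_{E\setminus F(S)})\in\cH$. Hence
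\[
\nu_{S\cup\{v\}}(\zeta)^2=\langle\zeta,M_S\zeta\rangle ,
\]
where the inner product is that of $\nu:=\nu_S\otimes\euc$. So $M_S$ is positive for $\nu$, and $\nu_{S\cup\{v\}}=\nu\circ M_S^{1/2}$. By Lemma \ref{lem.open}(1), the spectrum of $M_S$ lies in $[e^{-8c},e^{8c}]$. The same is true of the spectrum of $M_{S_r}$, and we define
\[
g=M_{S_r}^{1/2}\in\End(V_{S_r\cup\{v\}}).
\]

For the rest of this subsection, operator norms are taken with respect to $\nu$. By \eqref{eq.local}, the norm $\eta$ of $M_S-M_{S_r}$ is at most $C_me^{-\mu r/2}$. Both square roots are given by Cauchy's formula along the curve at distance $\frac12e^{-8c}$ from $[e^{-8c},e^{8c}]$. On this curve the resolvent of the self-adjoint operator $M_S$ has norm at most $2e^{8c}$. If $\eta\leq\frac14e^{-8c}$, a Neumann series shows that the two resolvents differ by at most $C\eta$, and so $M_S^{1/2}-g$ has norm at most $C\eta$. Since $M_S^{1/2}\geq e^{-4c}$, there is a constant $r_m\in\mathbb N$ such that
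\begin{equation}\label{eq.site}
\delta\big(\nu_{S\cup\{v\}},\,(\nu_S\otimes\euc)\circ g\big)\leq C_me^{-\mu r/2}\qquad\text{for }r\geq r_m .
\end{equation}
This is assertion (3) of Theorem \ref{thm.A}.

\subsection{Closing the induction}\label{sub.close}

Let $S=S'\sqcup S''\in\cS_{m+1}$ and $J$ be as in assertion (2), with $r\geq r_m$. We build up $S'$ one site at a time. Suppose that $R\subset S'$ has been built, and that the next site $v$ lies $j+1$ rows away from $J$, so that $j\geq r$.

The sets $R$ and $R\cup S''$ agree within $j$ rows of $v$. So \eqref{eq.site} applies to both of them with \emph{the same} operator $g$. Thus, up to errors $C_me^{-\mu j/2}$ in the metric $\delta$, the two norms
\[
\nu_{R\cup\{v\}\cup S''}\qquad\text{and}\qquad\nu_{R\cup\{v\}}\otimes\nu_{S''}
\]
are obtained from $\nu_{R\cup S''}$ and $\nu_R\otimes\nu_{S''}$ by tensoring with $\euc$ and precomposing with $g$. Therefore
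\[
\Delta\big(F(R\cup\{v\}),F(S'')\big)\leq\Delta\big(F(R),F(S'')\big)+2C_me^{-\mu j/2}.
\]
We start from $\Delta(\varnothing,F(S''))=0$, and each value of $j$ occurs at most six times. Hence $\Delta(F(S'),F(S''))\leq C_me^{-\mu r/2}$, which is assertion (2).

Finally, let $S\in\cS_{m+1}$ and $J$ be arbitrary. Let $S''$ be the part of $S$ in the rows of $J$, and let $S'$ be the part lying more than $r_m$ rows away from $J$. The pair $(F(S)[J],F(S)[J^c])$ is obtained from $(F(S''),F(S'))$ by adding or removing at most $Cr_m$ bonds. So assertion (1) follows from assertion (2) and Lemma \ref{lem.open}(2). This completes the induction and the proof of Theorem \ref{thm.A}. \qed

\part{The path to a product state}\label{part.path}

In this part we change the bonds. The main tool is the gap criterion of \S\ref{sec.oned}. We apply it twice: to lines of defects in \S\ref{sec.defects}, and to the strips that remain after cutting in \S\ref{sec.path}.

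\section{Gaps in one dimension}\label{sec.oned}

Let $(\cZ_y)_{y\in\ZZ/n}$ be subspaces of a finite-dimensional Hilbert space. For $I\subset\ZZ/n$, put $\cZ_I=\bigcap_{y\in I}\cZ_y$, and let $Q_I$ be the orthogonal projection onto $\cZ_I$. The constant in the first hypothesis below may be arbitrarily large.

\begin{proposition}\label{prop.oned}
Suppose that for some $M\geq2$ and all disjoint arcs $I$ and $J$ we have
\begin{enumerate}
\item $1-Q_{I\cup J}\leq M\big((1-Q_I)+(1-Q_J)\big)$, and
\item $\|[Q_I,Q_J]\|\leq Me^{-\operatorname{dist}(I,J)/M}$.
\end{enumerate}
Then $1-Q_{\ZZ/n}\leq C\sum_y(1-Q_y)$, where $C$ depends only on $M$.
\end{proposition}

In the proof, which occupies the next two subsections, constants depend only on $M$.

\subsection{Decay of angles}

Let $\alpha(\ell)$ be the supremum of $\|Q_IQ_J-Q_{I\cup J}\|$ over intervals $I=[a,b')$ and $J=[b,a')$ with
\[
a\leq b\leq b'\leq a',\qquad b'-b\geq\ell,\qquad a'-a\leq n/2 .
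\]
(We put $\alpha(\ell)=0$ if there are none.) This is a nonincreasing function of $\ell$. Apply hypothesis (1) to $I$ and $J\setminus I$, and note that $1-Q_{J\setminus I}\leq1-Q_J$. By \eqref{eq.jordan}, we get $\alpha(0)\leq\beta:=1-1/M$.

Suppose that $b'-b\geq3\ell$. Put $I'=[a,b+\ell)$, $J'=[b'-\ell,a')$ and $Q=Q_{I\cup J}$. Since $Q_IQ_J=Q_IQ_{I'}Q_{J'}Q_J$, we have
\[
Q_IQ_J-Q=(Q_IQ_{J'}-Q)(Q_{I'}Q_J-Q)+Q_I[Q_{I'},Q_{J'}]Q_J .
\]
The pairs $(I,J')$ and $(I',J)$ each have union $I\cup J$ and overlap $\ell$. The arcs $I'$ and $J'$ are at distance at least $\ell$. Hence
\[
\alpha(3\ell)\leq\alpha(\ell)^2+Me^{-\ell/M}.
\]
Put $\sigma=(1+\beta)/2$, and choose a constant $\ell_0$ such that $Me^{-3^j\ell_0/M}\leq\beta(\sigma-\beta)\sigma^j$ for all $j\geq0$. By induction, $\alpha(3^j\ell_0)\leq\beta\sigma^j$. So there is a constant $\tau\in(0,1]$ with
\begin{equation}\label{eq.alpha}
\alpha(\ell)\leq\min\{\beta,\,C\ell^{-\tau}\}\qquad\text{for }\ell\geq1 .
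\end{equation}

\subsection{From angles to a gap}

We conclude by the averaging argument of \cite{BCC,KL}. Let $\Gamma(p)$ be the least number such that $1-Q_I\leq\Gamma(p)\sum_{y\in I}(1-Q_y)$ for all intervals $I$ of length at most $\min\{p,n/2\}$. Hypothesis (1) gives $\Gamma(16)\leq M^{16}$.

Let $p\geq16$, and consider an interval of length $\ell\leq n/2$ with $3p/4<\ell\leq p$, which we label $[0,\ell)$. Put $t=\lfloor\sqrt{\ell/3}\rfloor$, and for $0\leq i<t$ put $b_i=\lceil\ell/3\rceil+it$. The intervals $[0,b_i+t)$ and $[b_i,\ell)$ have length at most $3p/4$. So \eqref{eq.jordan} gives
\[
(1-\alpha(t))(1-Q_{[0,\ell)})\leq\Gamma(3p/4)\Big(\sum_{y\in[0,\ell)}(1-Q_y)+\sum_{y\in[b_i,b_i+t)}(1-Q_y)\Big).
\]
The overlaps $[b_i,b_i+t)$ are disjoint. Averaging over $i$ therefore bounds the constant for this interval by $\Gamma(3p/4)(1+1/t)/(1-\alpha(t))$. By \eqref{eq.alpha}, it follows that
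\[
\Gamma(p)\leq(1+Cp^{-\tau/2})\,\Gamma(3p/4).
\]
The product of these factors along a geometric progression converges, so $\Gamma$ is bounded by a constant. Finally, divide $\ZZ/n$ into three arcs of length at most $n/2$, and apply hypothesis (1) twice. \qed

\section{Line defects}\label{sec.defects}

In this section we prove Theorem \ref{thm.B}. The main step is the following case.

\begin{proposition}\label{prop.defect}
There is a constant $\gamma_1$ such that for every thin set $S$, every $X\subset F(S)$ and every bond configuration $\omega$, the operator
\[
H=H_{\TT\setminus S}+\sum_{e\in X}h_e(\omega)
\]
has gap $\gamma_1$.
\end{proposition}

We work inside $\cK_S$ in \S\ref{sub.inside}, and extend to $\cH$ in \S\ref{sub.outside}. We pass to many lines in \S\ref{sub.many}.

\subsection{The gap along the line}\label{sub.inside}

For a set $I$ of rows, define
\[
\cZ_I=\omega_{X[I]}\otimes V_{F(S)\setminus X[I]}\subset(V_S,\nu_S)\cong\cK_S .
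\]
Then $\cZ_I=\bigcap_{y\in I}\cZ_y$ and $\cZ_{\ZZ/n}=\ker H$. We check the hypotheses of Proposition \ref{prop.oned} for disjoint arcs $I$ and $J$.

For the norm $\nu_{F(S)[I]}\otimes\nu_{F(S)[I^c]}$, the orthogonal projections onto $\cZ_I$ and $\cZ_J$ act on different factors, and so they commute. For that norm we therefore have
\[
\operatorname{dist}(\xi,\cZ_I\cap\cZ_J)^2\leq\operatorname{dist}(\xi,\cZ_I)^2+\operatorname{dist}(\xi,\cZ_J)^2 .
\]
By Theorem \ref{thm.A}(1), the same inequality holds for $\nu_S$ with a factor $e^{4K}$. This is hypothesis (1).

For hypothesis (2), we may assume that $s=\operatorname{dist}(I,J)$ exceeds a large constant. Let $S^I$ and $S^J$ be the parts of $S$ within $s/3$ rows of $I$ and of $J$, respectively. Then $X[I]\subset F(S^I)$ and $X[J]\subset F(S^J)$. By Theorem \ref{thm.A}(2),
\[
\delta(\nu_{S^I\cup S^J},\,\nu_{S^I}\otimes\nu_{S^J})\leq Ce^{-s/C}.
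\]
Now add the remaining sites of $S$ one at a time. For a site lying $j$ rows away from $I\cup J$, apply Theorem \ref{thm.A}(3) with $r=j-2$. The resulting operator acts only on bonds whose heights lie outside $I\cup J$. Each value $j>s/3$ occurs at most twelve times. Composing these operators and summing the errors, we obtain an invertible $g\in\End(V_{F(S)[(I\cup J)^c]})$ such that the norm
\[
\nu'=(\nu_{S^I}\otimes\nu_{S^J}\otimes\euc)\circ g
\]
satisfies $\varepsilon:=\delta(\nu_S,\nu')\leq Ce^{-s/C}$. Since $g$ preserves $\cZ_I$ and $\cZ_J$, the $\nu'$-orthogonal projections $Q_I'$ and $Q_J'$ onto these subspaces commute.

These projections are close to $Q_I$ and $Q_J$. Indeed, with norms taken in $\nu_S$, Pythagoras' theorem and the minimizing property of $Q_I'$ give
\[
\|(1-Q_I)\xi\|^2+\|(Q_I-Q_I')\xi\|^2=\|(1-Q_I')\xi\|^2\leq e^{4\varepsilon}\|(1-Q_I)\xi\|^2 .
\]
So $\|Q_I-Q_I'\|\leq(e^{4\varepsilon}-1)^{1/2}$, and likewise for $J$. This proves hypothesis (2).

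For $\xi\in\cK_S$, the vector $\prod_{e\in X[y]}(1-r_e)\xi$ lies in $\cZ_y$. Since $|X[y]|\leq9$, a telescoping sum gives $\|(1-Q_y)\xi\|\leq C\sum_{e\in X[y]}\|r_e\xi\|$. Proposition \ref{prop.oned} now yields
\begin{equation}\label{eq.poincare}
\operatorname{dist}(\xi,\ker H)^2\leq C\sum_{e\in X}\|r_e\xi\|^2\qquad\text{for }\xi\in\cK_S .
\end{equation}

\subsection{The gap on the whole space}\label{sub.outside}

Write $P=P_S$, and let $\xi\in\cH$. By the gap of $H_{\TT\setminus S}$ and \eqref{eq.poincare},
\begin{equation}\label{eq.split}
\operatorname{dist}(\xi,\ker H)^2\leq\gamma^{-1}\langle\xi,H_{\TT\setminus S}\,\xi\rangle+C\sum_{e\in X}\|r_eP\xi\|^2 .
\end{equation}
For $e\in X$ the operator $r_e$ preserves $\cK_S$, and so
\[
r_eP\xi=Pr_e\xi-Pr_e(1-P)\xi .
\]
The first term has norm at most $\kappa^2\|h_e(\omega)\xi\|$, by \eqref{eq.re}.

For the second, let $\Lambda(e,m)$ be the set of sites outside $S$ within distance $7(m+1)$ of $e$. Lemma \ref{lem.cluster}(1) writes $Pr_e(1-P)$ as a sum of operators $Z_m$ of norm at most $2\kappa^2\theta^m$, with $Z_m$ vanishing on $\ker H_{\Lambda(e,m)}$. Since $H_{\Lambda(e,m)}$ has gap $\gamma$, the Cauchy--Schwarz inequality gives
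\[
\|Pr_e(1-P)\xi\|^2\leq C\sum_{m\geq0}\theta^m\langle\xi,H_{\Lambda(e,m)}\xi\rangle .
\]
For fixed $m$, each bond lies in at most $C(m+1)^2$ of the regions $\Lambda(e,m)$. So the sum of the right side over $e$ is at most $C\langle\xi,H_{\TT\setminus S}\,\xi\rangle$. Hence the right side of \eqref{eq.split} is at most $C\langle\xi,H\xi\rangle$, which proves Proposition \ref{prop.defect}. \qed

\subsection{Parallel lines}\label{sub.many}

We now prove Theorem \ref{thm.B}. We may assume that $\gamma_1\leq1$. Put $L=4w(\gamma_1)$, with $w$ as in Lemma \ref{lem.glue}, and let $\omega$ be as in the theorem.

An arc $B$ of at most $L$ columns contains at most one of the chosen columns. Let $S$ consist of that column, if there is one, together with the two columns adjacent to $B$. Let $X$ be the set of bonds of $B$ that meet $S$, and put $B'=\TT\setminus(B\cup S)$. The operator of Proposition \ref{prop.defect} is then
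\[
H_B(\omega)+H_{B'} .
\]
The two summands act on disjoint sets of sites, and the second has a nonzero kernel. So $H_B(\omega)$ has gap $\gamma_1$. By Lemma \ref{lem.glue}, $H_\TT(\omega)$ has gap $\gamma'=\gamma_1/4$. \qed

\section{The path}\label{sec.path}

We prove Theorem \ref{thm.C} in \S\ref{sub.cut} and \S\ref{sub.strips}, and Corollary \ref{cor.D} in \S\ref{sub.plane}. We treat fermions in \S\ref{sub.fermions}.

\subsection{Cutting the torus into strips}\label{sub.cut}

To \emph{cut} a bond $e$ is to move $\omega_e$ along the normalization of the segment from $\Omega_e$ to $|00\rangle$. This segment stays away from zero, because $\langle00|\Omega_e\rangle>0$. On the physical space of the endpoints $u,v$ we have
\[
1-h_e(\omega)=W(W^*W)^{-1}W^*,\qquad\text{where }W=(T_u\otimes T_v)(\omega_e\otimes{\cdot}\,).
\]
The singular values of $W$ lie in $[1,\kappa^2]$. So $h_e(\omega)$ varies smoothly during a cut, with derivative bounded by a constant.

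Let $L$ be as in Theorem \ref{thm.B}. Since $n\geq2L$, we can choose at least two columns whose successive distances lie in $[L,2L)$. If $L$ divides $n$, we space them equally. Our path has two stages.
\begin{enumerate}
\item Simultaneously cut all bonds joining a chosen column to the column on its right.
\item Simultaneously cut all remaining bonds.
\end{enumerate}
We reparametrize so that the concatenation is smooth. The ground state is unique throughout, and it ends at a product state. Theorem \ref{thm.B} provides the gap during the first stage. It remains to treat the second.

\subsection{Trivializing the strips}\label{sub.strips}

Let $\omega$ be a configuration in the second stage, and let $e=uv$ be a bond cut in the first. Then $h_e(\omega)=1-p_up_v$, where $p_u$ is the orthogonal projection at the site $u$ onto the vectors whose half of $e$ is $|0\rangle$, and similarly for $p_v$. These projections commute, so
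\[
h_e(\omega)\geq\tfrac12\big((1-p_u)+(1-p_v)\big).
\]
It follows that $H_\TT(\omega)\geq\frac12\sum_\Sigma H^\Sigma$, and that the two sides have the same kernel. Here $\Sigma$ ranges over the strips between the cuts, and $H^\Sigma$ is the sum of the terms $h_e(\omega)$ and $1-p_u$ supported in $\Sigma$. Different strips share no sites, so it suffices to bound the gap of each $H^\Sigma$.

The space of a strip is the tensor product of its bonds and of its halves of the cut bonds. At each height there are at most $4L$ of these factors. Let $\cZ_y$ be the subspace in which the factors of height $y$ carry their prescribed vectors. We again check the hypotheses of Proposition \ref{prop.oned}.
\begin{itemize}
\item For an arc $I$, only two rows of sites carry factors with heights both inside and outside $I$. Replacing $T_v$ by the identity at these sites changes the norm by a factor of at most $\kappa^{4L}$, and makes it a tensor product between the heights in $I$ and the rest. As in \S\ref{sub.inside}, this gives hypothesis (1).
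\item The projection $Q_I$ is supported on the rows in $I\cup(I+1)$. So $Q_I$ and $Q_J$ commute when $\operatorname{dist}(I,J)\geq2$, which gives hypothesis (2).
\end{itemize}
Finally, the telescoping argument preceding \eqref{eq.poincare}, together with \eqref{eq.re} and its analog for half-bonds, bounds $1-Q_y$ by a constant times the sum of the terms of $H^\Sigma$ at height $y$. So the gap of $H^\Sigma$ is bounded below by a constant. This proves Theorem \ref{thm.C}. \qed

\subsection{From the plane to the torus}\label{sub.plane}

In the situation of Corollary \ref{cor.D}, put $w_1=w(\gamma)$ and $w_2=w(\gamma/4)$, and suppose that $n\geq8\max\{w_1,w_2\}$. Let $\Lambda\subset\TT$, and let $B$ be an arc of at most $4w_2$ columns. The part of $\Lambda\cap B$ in any arc of at most $4w_1$ rows is a copy of a finite subset of $\ZZ^2$, so its Hamiltonian has gap $\gamma$. By Lemma \ref{lem.glue} for rows, $H_{\Lambda\cap B}$ has gap $\gamma/4$. By the same lemma for columns, $H_\Lambda$ has gap $\gamma/16$. Thus the PEPS is uniformly gapped, and Theorem \ref{thm.C} applies. \qed

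\subsection{Fermions}\label{sub.fermions}

For a fermionic PEPS, all spaces are $\ZZ/2$-graded, tensor factors are reordered by the Koszul sign rule, and the $T_v$ and $\omega_e$ are even. We take $|00\rangle$ to be a product of homogeneous unit vectors having positive overlap with $\Omega_e$. Such a product exists and is even.

We use homogeneous bases throughout. All orthogonal projections above are then even, as are the operators $r_e$, $q$, $M_S$ and $g$, so no signs arise in commuting them. The only operators that may be odd are the $a_i$ and $b_i$, the products $a_i^*a_j$, and the compressions of these products and their differences. All of them are homogeneous, so Lemmas \ref{lem.open}(3), \ref{lem.step} and \ref{lem.opnorm} are only needed for homogeneous operators.

For homogeneous $x$, extension to a tensor product preserves the operator norm, and $x^*x$ is even. In the proof of Lemma \ref{lem.step}, moving $a_i$ past $A$ and past $A_{S'}$ produces the same sign, which does not affect the estimate. In \S\ref{sub.site}, the formula for $M_S$ holds as written, as an ordinary tensor product of matrices, if we place $V_G$ first and $V_{S_r}$ second. With these conventions, the proofs are unchanged.

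\end{document}
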